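\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb}
\allowdisplaybreaks

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[A sharp isoperimetric inequality for K\"ahler manifolds]{A sharp isoperimetric inequality for K\"ahler manifolds\\ and real hypersurfaces with isometric Reeb flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp, dimension-free lower bound for the Cheeger constant of a compact K\"ahler manifold in terms of its Ricci and orthogonal Ricci curvatures, and show that the extremal regions are bounded by real hypersurfaces with isometric Reeb flow. As an application we solve the isoperimetric problem, for volumes near one half of the total, in odd-dimensional complex projective spaces and in three infinite families of Hermitian symmetric spaces of higher rank.
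\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

This article is about the isoperimetric problem in compact K\"ahler manifolds. The basic comparison result under a positive lower Ricci bound is the L\'evy--Gromov inequality \cite{Gr}. Its model space is the round sphere, and it is never sharp for a K\"ahler manifold of complex dimension greater than one. We prove a K\"ahler counterpart which is sharp at half the total volume. The part of the equator is played by real hypersurfaces with isometric Reeb flow. These were classified in complex projective spaces by Okumura \cite{Ok}, and in all irreducible Hermitian symmetric spaces of compact type by Berndt and Suh \cite{BS}.

There are two main results. The first concerns an arbitrary compact K\"ahler manifold $\bar M$, with complex structure $J$ and curvature tensor $\bar R$. For a unit vector $X$ we write $K(X)=\la \bar R(X,JX)JX,X\ra$ for the holomorphic sectional curvature and
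\[
\Ric^\perp(X)=\Ric(X,X)-K(X)
\]
for the orthogonal Ricci curvature (see \cite{NZ}). The volume and the perimeter of $\Omega\subset\bar M$ are denoted by $|\Omega|$ and $|\partial\Omega|$. For a real number $N\ge1$ we put
\[
h_N=\left(\int_0^{\pi/4}\cos^N(2t)\,dt\right)^{-1}=\frac{4\,\Gamma(\frac N2+1)}{\sqrt\pi\,\Gamma(\frac{N+1}2)}.
\]

\begin{thm}\label{main}
Let $\bar M$ be a compact connected K\"ahler manifold and $N\ge1$ a real number such that
\begin{equation}\label{curv}
\Ric\ge 2N+2,\qquad \Ric^\perp\ge 2N-2 .
\end{equation}
Then every set $\Omega\subset\bar M$ of finite perimeter with $0<|\Omega|\le\frac12|\bar M|$ satisfies
\begin{equation}\label{cheeger}
|\partial\Omega|\ge h_N\,|\Omega| .
\end{equation}
Equality holds if and only if $\Omega=\{\varphi>0\}$ up to a null set, where $\varphi$ is a nonconstant smooth function with
\begin{equation}\label{isop}
|\nabla\varphi|^2=4(1-\varphi^2),\qquad \Delta\varphi=-4(N+1)\varphi .
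\end{equation}
In this case $|\Omega|=\frac12|\bar M|$, and $\{\varphi=0\}$ is a minimal real hypersurface with isometric Reeb flow whose shape operator annihilates the Reeb vector field.
\end{thm}

Any bounds $\Ric\ge\Lambda$ and $\Ric^\perp\ge\Lambda^\perp$ with $0\le\Lambda^\perp<\Lambda$ take the form \eqref{curv} after scaling. The number $N$ need not be the dimension. In fact \eqref{curv} passes from two manifolds to their product. For $\CC P^n$ one can take $N=n$, and then \eqref{cheeger} improves the L\'evy--Gromov bound by a factor tending to $\sqrt2$.

The second result concerns an irreducible Hermitian symmetric space $\bar M$ of compact type. We normalize the metric so that $\max K=4$, and define $N$ by $\Ric=2N+2$. Then \eqref{curv} holds.

\begin{thm}\label{hss}
Let $\bar M$ be an irreducible Hermitian symmetric space of compact type, normalized as above. Equality holds in \eqref{cheeger} if and only if $\Omega$ is congruent, up to a null set, to the solid tube of radius $\pi/4$ around the totally geodesic submanifold $\Sigma$, where
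\begin{itemize}
\item[(i)] $\bar M=\CC P^{2k+1}$, $\Sigma=\CC P^k$ and $N=2k+1$, $k\ge0$;
\item[(ii)] $\bar M=G_k(\CC^{2k})$, $\Sigma=G_k(\CC^{2k-1})$ and $N=2k-1$, $k\ge2$;
\item[(iii)] $\bar M=G_2^+(\RR^{2r})$, $\Sigma=\CC P^{r-1}$ and $N=2r-3$, $r\ge3$;
\item[(iv)] $\bar M=SO_{2r}/U_r$, $\Sigma=SO_{2r-2}/U_{r-1}$ and $N=2r-3$, $r\ge5$.
\end{itemize}
Each of these spaces has Cheeger constant $h_N$. For each of them there is an $\varepsilon>0$ such that the isoperimetric regions with $\big||\Omega|/|\bar M|-\frac12\big|<\varepsilon$ are, up to congruence, precisely the solid tubes around $\Sigma$ with these volumes.
\end{thm}

As far as we know, these are the first isoperimetric regions of large volume to be determined in irreducible symmetric spaces of higher rank. Berger \cite{Be} conjectured that the isoperimetric regions of a projective space are tubes around projective subspaces. Case (i) gives:

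\begin{cor}
Berger's conjecture holds in $\CC P^n$, for every odd $n$, for all volumes in a neighborhood of $\frac12|\CC P^n|$.
\end{cor}

We do not settle the conjecture for all volumes, and our $\varepsilon$ is not explicit. Theorem \ref{main} also bounds the area of minimal hypersurfaces.

\begin{cor}\label{minimal}
Under the assumptions of Theorem \ref{main}, every closed embedded minimal hypersurface $M$ of $\bar M$ has area $|M|\ge\frac12h_N|\bar M|$. Equality holds if and only if $M=\{\varphi=0\}$ with $\varphi$ as in \eqref{isop}. In the spaces {\rm(i)--(iv)}, the tube of radius $\pi/4$ around $\Sigma$ is therefore the unique such hypersurface of least area, up to congruence.
\end{cor}

We mention the closest earlier work. In $\CC P^n$, isoperimetric regions of small volume are geodesic balls \cite{Na}, and stable hypersurfaces were studied under a curvature restriction in \cite{BMR}. For real projective spaces see \cite{RR,Vi}, and for the noncompact symmetric spaces of rank one see \cite{Ka}. Barthe \cite{Ba} solved the half-volume problem in products of spheres. Ram\'irez-Luna \cite{RL} investigated the min-max hypersurfaces of projective spaces. In case (i), Corollary \ref{minimal} also follows, by lifting to the sphere, from the recent proof of the Solomon--Yau conjecture \cite{OA}. Functions such as $\varphi$, with holomorphic and geodesic gradient, are studied in \cite{DP}. Finally, Theorem \ref{main} is an $L^1$ analogue of the estimate $\lambda_1\ge2\Lambda$ of Lichnerowicz \cite{Li} for K\"ahler manifolds with $\Ric\ge\Lambda$.

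Here is an outline of the proof. Given a function $f$ with mean zero and $|f|\le1$, we solve $\Delta u=-f$. The level hypersurfaces of $u$ satisfy three divergence identities. The first is the one behind Reilly's formula \cite{Re}. The second is its analogue for the Reeb vector field (compare \cite{Wa}). The third is the Riccati equation for the normal curvature in the Reeb direction. We combine them with weights depending on $|\nabla u|$, in the spirit of the monotonicity formulas of potential theory \cite{AM}. For one particular choice of weights, dictated by the tubes in Theorem \ref{hss}, the error terms form a positive definite quadratic form. Integration gives $h_N\int f^2\le\int|\nabla f|$, which implies \eqref{cheeger}. Among the error terms are those measuring the failure of the Reeb flow to be isometric, and so the classification in \cite{BS} determines the cases of equality.

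\section{Level hypersurfaces in K\"ahler manifolds}\label{level}

In this section $u$ is a smooth function on a K\"ahler manifold $\bar M$, and we work on the open set where $q=|\nabla u|$ is positive. We put
\[
\nu=\nabla u/q,\qquad \xi=J\nu,\qquad \mathcal C=\{\nu,\xi\}^\perp,\qquad SX=\nabla_X\nu\quad(X\perp\nu).
\]
Thus $\xi$ is the Reeb vector field and $S$ is the shape operator of the level hypersurfaces with respect to $-\nu$. We write
\[
H=\tr S,\qquad S\xi=\alpha\xi+U\quad(U\in\mathcal C),\qquad G=\nabla_\nu\nu,\qquad \kappa=\la G,\xi\ra .
\]
The compression of $S$ to $\mathcal C$ is $S^++S^-$, where $S^+$ commutes and $S^-$ anticommutes with $J$. Hence
\[
|S|^2=\alpha^2+2|U|^2+|S^+|^2+|S^-|^2 .
\]
A level hypersurface has isometric Reeb flow if and only if $U=0$ and $S^-=0$ along it (see \cite[Section 2]{BS}). With $\sigma=\nu(\log q)$ we have
\begin{equation}\label{grad}
\nabla\log q=\sigma\nu+G,\qquad \Delta u=q(H+\sigma).
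\end{equation}
We abbreviate $\Ric(\nu,\nu)$, $K(\nu)$ and $\Ric^\perp(\nu)$ by $\Ric$, $K$ and $\Ric^\perp$.

\begin{prop}\label{div}
The vector fields $Y_1=H\nu-G$, $Y_2=\alpha\nu-\kappa\xi$ and $Y_3=Y_2-JU$ satisfy
\begin{align*}
\dv Y_1&=H^2-|S|^2-\Ric,\\
\dv Y_2&=H\alpha-\alpha^2-|U|^2-3\la G,JU\ra-K,\\
\dv Y_3&=|S^+|^2-|S^-|^2-2\la G,JU\ra-\Ric .
\end{align*}
\end{prop}

\begin{proof}
Every vector field $Y$ satisfies
\[
\dv\big((\dv Y)Y-\nabla_YY\big)=(\dv Y)^2-\tr(\nabla Y\circ\nabla Y)-\Ric(Y,Y).
\]
For $Y=\nu$ this is the first equation. Now take $Y=\xi$, and let $G_{\mathcal C}=G-\kappa\xi$. Since $\nabla\xi=J\nabla\nu$, we have for $X\in\mathcal C$
\[
\nabla_\nu\xi=-\kappa\nu+JG_{\mathcal C},\qquad \nabla_\xi\xi=-\alpha\nu+JU,\qquad
\nabla_X\xi=-\la U,X\ra\nu+J(S^++S^-)X .
\]
Therefore $\dv\xi=-\kappa$, $(\dv\xi)\xi-\nabla_\xi\xi=Y_3$ and
\[
\tr(\nabla\xi\circ\nabla\xi)=\kappa^2+2\la G,JU\ra-|S^+|^2+|S^-|^2 .
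\]
This gives the third equation. For the second we differentiate $\alpha=\la\nabla_\xi\nu,\xi\ra$. Using $[\nu,\xi]=-\kappa\nu+JG_{\mathcal C}-\alpha\xi-U$, we get
\begin{align*}
\nu(\alpha)&=\la\nabla_\xi G,\xi\ra-K+\la\nabla_{[\nu,\xi]}\nu,\xi\ra+\la S\xi,\nabla_\nu\xi\ra\\
&=\big(\xi(\kappa)-\la G,JU\ra\big)-K-\big(\kappa^2+\la G,JU\ra+\alpha^2+|U|^2\big)-\la G,JU\ra .
\end{align*}
It remains to insert this into $\dv Y_2=\nu(\alpha)+H\alpha-\xi(\kappa)+\kappa^2$.
\end{proof}

Only the trace-free information in $S^+$ is out of reach of our estimates, and $|S^+|^2$ cancels in $\dv(Y_1+Y_3)$. This is why the dimension will not appear.

\section{The weight functions}\label{weights}

This section concerns functions of one variable. Fix $N\ge1$. For $0\le t<\pi/4$ put $c=\cos2t$ and $T=2\tan2t$. Denoting $d/dt$ by a dot, we have $\dot c=-Tc$ and $\dot T=T^2+4$. For a function $\varphi=\sin 2t$ as in \eqref{isop}, the level hypersurfaces have area proportional to $c^N$, and $H=-NT$, $\alpha=-T$. We define positive functions
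\[
q=c^{-N}\int_t^{\pi/4}c^N,\qquad w=c^{1-N}\int_t^{\pi/4}c^{N-1}q,\qquad \gamma=Nc^{2-N}\int_t^{\pi/4}Tc^{N-2}w ,
\]
and put $q_0=q(0)=1/h_N$. They satisfy
\begin{equation}\label{ode}
\dot q=NTq-1,\qquad \dot w=(N-1)Tw-q,\qquad \dot\gamma=(N-2)T\gamma-NTw .
\end{equation}
As $\delta=\pi/4-t$ tends to $0$, we have $T=\delta^{-1}+O(\delta)$, $q=\delta/(N+1)+O(\delta^3)$ and $w,\gamma=O(\delta^2)$. We shall use the abbreviations
\begin{gather*}
e=w-\gamma,\qquad m=Nw+\gamma,\qquad b=q+Tm,\\
\theta=Tq,\qquad \beta=1-N\theta,\qquad d=\beta-\theta,\qquad \rho=4q-Td=(T^2+4)q-T\beta .
\end{gather*}
Then $d=O(\delta^2)$ and $\rho=O(\delta)$, and \eqref{ode} gives
\begin{equation}\label{ode2}
\begin{gathered}
\dot q=-\beta,\qquad \dot\theta=\rho,\qquad \dot\beta=-N\rho,\qquad \dot d=-(N+1)\rho,\\
\dot\rho=NT\rho-2(T^2+4)d,\qquad \dot m=(N-2)Tm-Nq .
\end{gathered}
\end{equation}
The function $F=(T^2+4)m-\beta$ is bounded and satisfies $\dot F=NTF$. So $c^NF$ is constant, and $F=0$. Thus
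\begin{equation}\label{m}
(T^2+4)m=\beta,\qquad q-Tm=\rho m/\beta,\qquad \dot b=T\dot m .
\end{equation}

All our inequalities come from the following observation.

\begin{lm}\label{comp}
Let $F$ be a $C^1$ function on $[0,\pi/4)$ which tends to $0$ at $\pi/4$. Suppose that $\dot F\le gF$, where $g$ is continuous and bounded below. Then $F\ge0$. If $\dot F<gF$ for $t>0$, then $F>0$ on $[0,\pi/4)$.
\end{lm}

\begin{proof}
The function $F\exp(-\int_0^tg)$ is nonincreasing, respectively decreasing, and tends to $0$.
\end{proof}

Since $\dot d=(N+1)Td-4(N+1)q$, the lemma gives $d>0$. Then \eqref{ode2} and the lemma give $\rho>0$. In particular
\[
0<d\le\beta\le1,\qquad \beta\ge\frac1{N+1},
\]
and $t\mapsto q$ is a decreasing diffeomorphism of $[0,\pi/4)$ onto $(0,q_0]$. We may therefore regard all our functions as functions of $q$. We write
\[
F'=q\,\frac{dF}{dq}=-\frac q\beta\,\dot F .
\]
From \eqref{ode} and \eqref{m} we get
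\begin{equation}\label{prime}
\beta w'=q^2-(N-1)\theta w,\qquad \beta\gamma'=\theta(Ne+2\gamma),\qquad b'=T(Nw'+\gamma').
\end{equation}

\begin{prop}\label{ineq}
On $[0,\pi/4)$ we have
\[
0<\gamma<w,\qquad \gamma'\ge0,\qquad w+\gamma\le w'\le2w,\qquad (e+\gamma')^2<4\gamma(w'-w).
\]
\end{prop}

\begin{proof}
Put $LF=\dot F-(N-1)TF$. By \eqref{ode} and \eqref{m},
\begin{equation}\label{L}
L\gamma=-Tm,\qquad Le=Tm-q=-\rho m/\beta .
\end{equation}
Lemma \ref{comp} gives $e>0$, and then $\gamma'\ge0$ by \eqref{prime}.

Next let $F=2d\beta-(N+1)q\rho$. Using \eqref{ode2} and $(N+1)\theta=1-d$, we find
\[
\dot F=(N+1)TF-(N-1)d\rho .
\]
Hence $F\ge0$. Multiplying also by $T$, we obtain
\begin{equation}\label{turan}
(N+1)q\rho\le2d\beta,\qquad (1-d)\rho\le2Td\beta .
\end{equation}

Now consider
\[
Z=\beta(w'-w-\gamma)=q^2-(1-\theta)w-\beta\gamma=q\rho m/\beta-d(w+\gamma),
\]
where we have used \eqref{prime} and \eqref{m}. Differentiating the middle expression gives
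\begin{equation}\label{LZ}
LZ=-\beta(q-Tm)+\rho(w+N\gamma)=-(N-1)\rho e .
\end{equation}
So $Z\ge0$. The last expression for $Z$, together with \eqref{turan}, gives $Z\le\frac{N-1}{N+1}de$. Therefore
\begin{equation}\label{wprime}
0\le w'-w-\gamma\le\frac{N-1}{N+1}\,e ,
\end{equation}
which implies $w+\gamma\le w'\le 2w$.

For the last inequality put
\[
y=\beta(2\gamma-e-\gamma')=2d\gamma-e .
\]
From \eqref{L}, \eqref{turan}, $d\le\beta$ and $m=Ne+(N+1)\gamma$ we get
\begin{equation}\label{Ly}
\begin{aligned}
Ly&=-2(N+1)\rho\gamma-2dTm+\rho m/\beta\\
&\le\rho\big(dm/\beta-2(N+1)\gamma\big)\le\rho\big(Ne-(N+1)\gamma\big).
\end{aligned}
\end{equation}
Let $\lambda=\frac{N-1}{N+2}$ and $\tilde y=y+\lambda d^2\gamma$. We have $L(d^2\gamma)\le-2(N+1)d\rho\gamma$ and $e\le(2+\lambda)d\gamma-\tilde y$. Since $N(2+\lambda)-2(N+1)\lambda=N+1$, it follows that
\[
L\tilde y\le-N\rho\,\tilde y-(N+1)(1-d)\rho\gamma .
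\]
As $\rho$ is bounded and $d<1$ for $t>0$, Lemma \ref{comp} gives $\tilde y>0$. Hence
\begin{equation}\label{egamma}
e<(2+\lambda)\gamma=\frac{3(N+1)}{N+2}\,\gamma .
\end{equation}
Combining \eqref{LZ}, \eqref{Ly} and \eqref{egamma}, we find
\[
L\big(y+\tfrac23Z\big)\le\rho\big(\tfrac{N+2}3\,e-(N+1)\gamma\big)<0,
\]
and so $y+\frac23Z>0$. In terms of $p=(w'-w)/\gamma$ this says that
\[
\frac{e+\gamma'}{\gamma}<2+\frac23(p-1).
\]
By \eqref{wprime} and \eqref{egamma} we have $1\le p\le4$. On this interval $2+\frac23(p-1)\le2\sqrt p$, by concavity of the square root. Since $e+\gamma'>0$, the assertion follows.
\end{proof}

We now introduce two quadratic forms, the first in real variables $x,y$ and the second in tangent vectors $G,U$:
\begin{align*}
\mathcal Q(x,y)&=(w'-w)x^2+(e+\gamma')xy+\gamma y^2,\\
\mathcal B(G,U)&=w'|G|^2+(w'-w+3\gamma)\la G,JU\ra+(w+\gamma)|U|^2 .
\end{align*}

\begin{cor}\label{forms}
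The forms $\mathcal Q$ and $\mathcal B$ are positive definite for $0<q\le q_0$. Moreover, $0<b<q_0$ for $0<q<q_0$. At $q=q_0$ we have
\begin{equation}\label{end}
T=0,\qquad b=q_0,\qquad 4m=1,\qquad w'=q_0^2,\qquad \gamma'=0 .
\end{equation}
\end{cor}

\begin{proof}
The statement on $\mathcal Q$ is contained in Proposition \ref{ineq}. With $\mu=w+\gamma$ we have $0\le w'-\mu\le e<\mu$. So the discriminant of $\mathcal B$ is
\[
(w'+\mu-2e)^2-4w'\mu=(w'-\mu)^2-4e(w'+\mu-e)\le e(5e-8\mu)<0 .
\]
Equation \eqref{end} follows from \eqref{m} and \eqref{prime}. Finally, $b'>0$ for $q<q_0$ by \eqref{prime}.
\end{proof}

The next identities will allow us to complete a square.

\begin{lm}\label{square}
For $0<q\le q_0$ we have
\begin{align*}
b-b'-w'/q&=-T\big(2N(w'-w)+e+\gamma'\big),\\
\gamma'/q&=T\big(N(e+\gamma')+2\gamma\big),\\
b'/q&=\mathcal Q(NT,T)+1-4m .
\end{align*}
\end{lm}

\begin{proof}
Since $\beta/q=1/q-NT$, the first two equations are restatements of \eqref{prime}. For the third, $\mathcal Q(NT,T)=NTb'-(N-1)T^2m$. On the other hand, by \eqref{ode2} and \eqref{m},
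\[
(1/q-NT)\,b'=-T\dot m=NTq-(N-2)T^2m=1-4m-(N-1)T^2m .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $\bar M$ be as in Theorem \ref{main}. Let $f$ be a smooth function with $\int f=0$ and $|f|\le1$, and let $u$ solve
\[
\Delta u=-f .
\]
We use the notation of Section \ref{level} and evaluate the functions of Section \ref{weights} at $q=|\nabla u|$. For $q>q_0$ we let $w$, $\gamma$ and $b$ keep their values at $q_0$, and we put $k=q_0(q-q_0)$. For $q\le q_0$ we put $k=0$. We denote by $\mathcal Q_0$ the form $\mathcal Q$ at $q=q_0$. On $\{q>0\}$ define
\[
X=w(Y_1+Y_3)+(\gamma-w)Y_2+kY_1+fb\,\nu
\]
and
\[
\mathcal E=
\begin{cases}
\mathcal Q(H+fNT,\alpha+fT)+\mathcal B(G,U)+2w|S^-|^2+4m(1-f^2)&\text{if }q\le q_0,\\
\mathcal Q_0(H,\alpha)+k&\text{if }q>q_0 .
\end{cases}
\]
By Corollary \ref{forms} we have $\mathcal E\ge0$.

\begin{prop}\label{key}
Almost everywhere on $\{q>0\}$ we have
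\[
\dv X\le b\,\la\nabla f,\nu\ra-f^2-\mathcal E .
\]
\end{prop}

\begin{proof}
By \eqref{grad} we have $\sigma=-H-f/q$. Assume first that $q\le q_0$. (On $\{q=q_0\}$ the gradient of $q$ vanishes almost everywhere, so the corners of the weights do not affect the chain rule.) Proposition \ref{div} and \eqref{grad} give
\begin{align*}
\dv X-b\la\nabla f,\nu\ra
&=w\big(H^2-\alpha^2-2|U|^2-2|S^-|^2-2\la G,JU\ra-2\Ric\big)\\
&\quad+(\gamma-w)\big(H\alpha-\alpha^2-|U|^2-3\la G,JU\ra-K\big)\\
&\quad+w'\big(\sigma H-|G|^2-\la G,JU\ra\big)+\gamma'(\sigma\alpha-\kappa^2)+f(bH+b'\sigma)\\
&=D-\mathcal B(G,U)-\gamma'\kappa^2-2w|S^-|^2-(w+\gamma)\Ric-e\Ric^\perp ,
\end{align*}
where
\[
D=-\mathcal Q(H,\alpha)+f\Big(b-b'-\frac{w'}q\Big)H-f\,\frac{\gamma'}q\,\alpha-f^2\,\frac{b'}q .
\]
By Lemma \ref{square},
\[
D=-\mathcal Q(H+fNT,\alpha+fT)-f^2(1-4m).
\]
Since $e>0$, the assumption \eqref{curv} gives
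\[
(w+\gamma)\Ric+e\Ric^\perp\ge(w+\gamma)(2N+2)+(w-\gamma)(2N-2)=4m .
\]
As $\gamma'\ge0$, the assertion follows in this case.

Now assume that $q>q_0$. Here $k'=q_0q=k+q_0^2$, and so
\[
\dv(kY_1)=-q_0^2H^2-fq_0H-k(|S|^2+\Ric)-q_0q\,|G|^2 .
\]
The remaining part of $X$ is treated as before, with constant weights. Using \eqref{end} we obtain
\begin{align*}
\dv X-b\la\nabla f,\nu\ra&\le-\mathcal Q_0(H,\alpha)-1-k\Ric\\
&\quad-\Big(q_0q\,|G|^2+(3\gamma-w)\la G,JU\ra+(w+\gamma)|U|^2\Big).
\end{align*}
The last bracket is nonnegative, because $|3\gamma-w|<2(w+\gamma)$ and, by \eqref{end} and Proposition \ref{ineq}, $q_0q\ge q_0^2\ge w+\gamma$. Since $f^2\le1\le\Ric$, the proof is complete.
\end{proof}

As $q\to0$, the functions $w,\gamma,w',\gamma'$ are $O(q^2)$, and $b,b'$ are $O(q)$. Each $qY_i$ is linear in $\nabla^2u$ with coefficients depending smoothly on $\nu$. Hence $|X|\le Cq$ and $|\nabla X|\le C$ on $\{q>0\}$, and $X$ extends by zero to a Lipschitz vector field on $\bar M$. Almost everywhere on $\{q=0\}$ we have $\dv X=0$ and $f=-\Delta u=0$. Put $b=0$ there. The divergence theorem now gives:

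\begin{cor}\label{functional}
Every smooth function $f$ with $\int f=0$ and $|f|\le1$ satisfies
\[
\int_{\bar M}f^2+\int_{\{q>0\}}\mathcal E\ \le\ \int_{\bar M}b\,|\nabla f|\ \le\ \frac1{h_N}\int_{\bar M}|\nabla f| .
\]
\end{cor}

\medskip
{\sc The inequality.} Let $\Omega$ have finite perimeter and $v=|\Omega|/|\bar M|\in(0,\frac12]$. From now on, $f$ denotes the function equal to $1$ on $\Omega$ and to $-v/(1-v)$ elsewhere. Then $\int f=0$, $|f|\le1$ and
\[
\int f^2=\frac{|\Omega|}{1-v},\qquad |Df|(\bar M)=\frac{|\partial\Omega|}{1-v}.
\]
We apply Corollary \ref{functional} to $f_j=e^{\Delta/j}f$. These functions converge to $f$ in $L^p$ for all $p<\infty$. Since $\Ric\ge0$, they satisfy $|\nabla f_j|\le e^{\Delta/j}|Df|$. The mean-zero solutions of $\Delta u_j=-f_j$ converge in $W^{2,p}$, and hence in $C^1$, to a solution of $\Delta u=-f$. Let $q=|\nabla u|$. Passing to the limit, we get
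\begin{equation}\label{limit}
\int f^2+\limsup_{j\to\infty}\int\mathcal E_j\ \le\ \int b(q)\,d|Df|\ \le\ q_0\,|Df|(\bar M),
\end{equation}
where $\mathcal E_j\ge0$ is the error term belonging to $f_j$. This proves \eqref{cheeger}.

\medskip
{\sc The case of equality.} Suppose that equality holds in \eqref{cheeger}. Then $\int\mathcal E_j\to0$, and $b(q)=q_0$ holds $|Df|$-almost everywhere. Along a subsequence, $f_j$ and $\nabla^2u_j$ converge almost everywhere, so we can apply Fatou's lemma.

Since $\Delta u=-f$ vanishes nowhere, $\{q=0\}$ is a null set. On $\{q>q_0\}$ we have $k>0$, so this open set is empty. Almost everywhere on $\{q=q_0\}$, Fatou's lemma gives $\mathcal Q_0(H,\alpha)=0$, and so $H=0$. But there $\sigma=0$ and $H=-f/q_0\ne0$ almost everywhere. So $\{q=q_0\}$ is a null set too. Consequently, almost everywhere on $\bar M$ we have $0<q<q_0$ and
\begin{equation}\label{rigid}
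f^2=1,\qquad G=U=0,\qquad S^-=0,\qquad H=-fNT,\qquad \alpha=-fT .
\end{equation}
In particular $v=\frac12$.

From \eqref{grad} and \eqref{rigid} we get $\nabla q=-f\beta\nu$. Thus the function $t=t(q)$, with values in $[0,\pi/4]$, is Lipschitz and satisfies $\nabla t=f\nu$. It vanishes $|Df|$-almost everywhere, because $b<q_0$ for $q<q_0$. By the product rule for functions of bounded variation, $\varphi=f\sin2t$ is therefore Lipschitz, and
\[
\nabla\varphi=2\cos(2t)\,\nu=\frac{2\cos2t}{q}\,\nabla u .
\]
The factor $\cos(2t)/q$ is a Lipschitz function of $q\in[0,q_0]$. So $\varphi\in W^{2,p}$, and \eqref{rigid} gives
\[
\nabla_\nu\nabla\varphi=-4\varphi\,\nu,\qquad \nabla_\xi\nabla\varphi=-4\varphi\,\xi,\qquad \nabla_V\nabla\varphi=2\cos(2t)\,S^+V\quad(V\in\mathcal C).
\]
Hence $\Delta\varphi=-4\varphi+2\cos(2t)H=-4(N+1)\varphi$. So $\varphi$ is smooth, it satisfies \eqref{isop}, and $\Omega=\{\varphi>0\}$ up to a null set.

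The Hessian of $\varphi$ commutes with $J$, which means that $J\nabla\varphi$ is a Killing vector field. Along the smooth hypersurface $\{\varphi=0\}$ it is twice the Reeb vector field, so the Reeb flow is isometric. The equations $H=0$ and $S\xi=0$ on $\{\varphi=0\}$ follow from the formulas for $\Delta\varphi$ and $\nabla_\xi\nabla\varphi$.

Conversely, let $\varphi$ be a nonconstant solution of \eqref{isop}. The sets $\{\varphi=\pm1\}$ are null, since $\Delta\varphi\ne0$ there. From $\int\dv(F(\varphi)\nabla\varphi)=0$, for arbitrary $F$, we see that the distribution of $\varphi$ has density $C(1-s^2)^{(N-1)/2}$ on $(-1,1)$. So $\Omega=\{\varphi>0\}$ has half the volume. By the coarea formula, $|\partial\Omega|=2C$ and $|\Omega|=2Cq_0$. Theorem \ref{main} is proved.

\section{Proof of Theorem \ref{hss} and Corollary \ref{minimal}}

Let $\bar M$ be an irreducible Hermitian symmetric space of compact type with $\max K=4$. It is an Einstein manifold of nonnegative curvature, so its Einstein constant $2N+2$ is at least $4$. Also $\Ric^\perp\ge2N-2$. Thus Theorem \ref{main} applies.

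We need the following result of Berndt and Suh (\cite[Theorem 1.1 and Section 4]{BS}), rescaled to our normalization.

\begin{thm}\label{BS}
A connected orientable real hypersurface of $\bar M$ has isometric Reeb flow if and only if it is congruent to an open part of a tube of radius $0<\tau<\pi/2$ around one of the following submanifolds $\Sigma$:
\[
\begin{array}{c|c|c|c}
\Sigma\subset\bar M& &m_1&m_2\\ \hline
\CC P^k\subset\CC P^r&0\le k\le r-1&2k&2(r-k-1)\\
G_k(\CC^r)\subset G_k(\CC^{r+1})&4\le2k\le r+1&2(r-k)&2(k-1)\\
\CC P^{r-1}\subset G_2^+(\RR^{2r})&r\ge3&2(r-2)&2(r-2)\\
SO_{2r-2}/U_{r-1}\subset SO_{2r}/U_r&r\ge5&2(r-2)&2(r-2)
\end{array}
\]
These tubes are orbits of cohomogeneity one actions. Their principal curvatures are $2\cot2\tau$ on $\RR\xi$, and $-\tan\tau$, $\cot\tau$, $0$ on subbundles of $\mathcal C$, the first two of which have ranks $m_1$ and $m_2$. On these four subbundles the normal Jacobi operator has the eigenvalues $4,1,1,0$.
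\end{thm}

Taking the trace of the normal Jacobi operator gives $N=1+\frac12(m_1+m_2)$.

Suppose that equality holds in \eqref{cheeger}. By Theorem \ref{main}, $\partial\Omega$ is a closed minimal hypersurface with isometric Reeb flow and $S\xi=0$. It is connected by Frankel's theorem. So it is one of the tubes in Theorem \ref{BS}. The equation $S\xi=0$ gives $\tau=\pi/4$, and minimality then gives $m_1=m_2$. This leaves exactly the cases (i)--(iv).

Conversely, in these cases $m_1=m_2=N-1$, and the tube of radius $\tau$ has area proportional to $\sin^N2\tau$. Since $\bar M$ is simply connected, the tubes with $0<\tau<\pi/2$ fill the complement of the two singular orbits. So the solid tube $\Omega_0$ of radius $\pi/4$ has half the volume and satisfies $|\partial\Omega_0|=h_N|\Omega_0|$. Explicitly, $\Omega_0$ or its complement is
\begin{itemize}
\item[(i)] $\{[z:z']:|z|>|z'|\}$, where $z,z'\in\CC^{k+1}$;
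\item[(ii)] $\{W:|P_We_1|^2>\frac12\}$, where $P_W$ is the orthogonal projection onto $W$;
\item[(iii)] $\{x\wedge y:\la I_0x,y\ra>0\}$, where $I_0$ is a fixed orthogonal complex structure on $\RR^{2r}$;
\item[(iv)] $\{I:\la Ie_1,e_2\ra>0\}$, where $I$ runs through the positively oriented orthogonal complex structures on $\RR^{2r}$.
\end{itemize}
In each case an isometry interchanges the two sides: respectively $z\leftrightarrow z'$, $W\mapsto W^\perp$, $x\wedge y\mapsto y\wedge x$, and conjugation by the rotation reversing $e_2$ and $e_3$. This proves the statements on equality and on the Cheeger constant.

\medskip
To treat nearby volumes we show that $M=\partial\Omega_0$ is nondegenerate up to isometries. On $M$ we have $|S|^2+\Ric=2(N-1)+2N+2=4N$. So the Jacobi fields of $M$ form the space
\[
\mathcal J=\{\psi\in C^\infty(M):\Delta_M\psi=-4N\psi\}.
\]

\begin{prop}\label{nondeg}
Every $\psi\in\mathcal J$ is the normal component of a Killing vector field of $\bar M$.
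\end{prop}

\begin{proof}
Let $\varphi$ be the function of Theorem \ref{main} for $\Omega_0$. Then $\varphi=\sin2t$, where $t\in[-\pi/4,\pi/4]$ is the signed distance from $M$. Put $s=\sin2t$ and $c=\cos2t$. Let $T_+$, $T_-$, $T_0$ be the subbundles of $\mathcal C$ on which $S$ equals $1$, $-1$, $0$. By Theorem \ref{BS}, the normal exponential map identifies the complement of the singular orbits with $M\times(-\pi/4,\pi/4)$. In these coordinates the metric of $M$ is multiplied by $c^2$, $1+s$, $1-s$, $1$ on $\RR\xi$, $T_+$, $T_-$, $T_0$, and the volume element is $c^N\,dt\,dM$.

Let $\psi\in\mathcal J$ with $\int_M\psi^2=1$, and put $\Psi=c\,\psi$. Then
\[
|\nabla\Psi|^2=4s^2\psi^2+(\xi\psi)^2+(1-s)|\nabla_+\psi|^2+(1+s)|\nabla_-\psi|^2+c^2|\nabla_0\psi|^2,
\]
where $\nabla_\pm\psi$ and $\nabla_0\psi$ are the components of the gradient on $M$. So $\Psi$ is a Lipschitz function on $\bar M$, and it has mean zero. The terms which are odd in $t$ integrate to zero, and $(N+1)\int c^N\,dt=(N+2)\int c^{N+2}\,dt$. Hence
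\[
\int_{\bar M}|\nabla\Psi|^2\le\int(4s^2+4N)c^N\,dt=4(N+1)\int c^{N+2}\,dt=4(N+1)\int_{\bar M}\Psi^2 .
\]
By the theorem of Lichnerowicz \cite{Li}, the first eigenvalue of $\bar M$ is at least $4(N+1)$, and for every eigenfunction with this eigenvalue $J\nabla\Psi$ is a Killing vector field. So our $\Psi$ is smooth and $J\nabla\Psi$ is Killing. Its normal component along $M$ is $-\xi\psi$.

Since $\xi$ is a Killing vector field on $M$, it acts on the finite-dimensional space $\mathcal J$. It remains to show that this action is injective. If $\xi\psi=0$, then $\la J\nabla\varphi,\nabla\Psi\ra=0$ on $\bar M$. Follow the normal geodesic from $x\in M$ up to $t=\pi/4$, and let $V$ be its tangent vector there. At that point $\nabla\varphi=0$ and $\nabla_V\nabla\varphi=-4V$, and hence $\nabla_{JV}\nabla\varphi=-4JV$. Differentiating $\la J\nabla\varphi,\nabla\Psi\ra=0$ in the direction $JV$ gives $V\Psi=0$. But $V\Psi=-2\psi(x)$, so $\psi=0$.
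\end{proof}

Now let $\Omega_j$ be isoperimetric regions with $|\Omega_j|\to\frac12|\bar M|$. A subsequence converges in $L^1$ to an isoperimetric region of half the volume. By what we have shown, we may take the limit to be $\Omega_0$. The $\Omega_j$ are uniformly almost minimizing and $M$ is smooth. By the standard regularity theory (see \cite[Chapter 26]{Ma} and \cite{MR}), for large $j$ the boundary $\partial\Omega_j$ is the normal graph of a function $\psi_j$ on $M$, it has constant mean curvature, and $\psi_j\to0$ in $C^{2,1/2}$.

By Proposition \ref{nondeg} and the implicit function theorem, we can move $\Omega_j$ by an isometry close to the identity so that $\psi_j$ is $L^2$-orthogonal to $\mathcal J$. Let $H(\psi)$ be the mean curvature of the graph of $\psi$, and let $\Pi$ be the projection onto $\mathcal J^\perp$. Near $0$, the map $\psi\mapsto\Pi H(\psi)$ is a diffeomorphism from $\mathcal J^\perp\cap C^{2,1/2}$ to $\mathcal J^\perp\cap C^{0,1/2}$, since its differential is $-(\Delta_M+4N)$. It maps the constant $t$ to the constant $-2N\tan2t$. As $H(\psi_j)$ is a small constant, $\psi_j$ must be constant. Thus $\Omega_j$ is congruent to a solid tube around $\Sigma$.

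It follows that every isoperimetric region with volume close enough to $\frac12|\bar M|$ is congruent to such a tube. Isoperimetric regions exist for every volume, and the radius of a tube is determined by its volume. This completes the proof of Theorem \ref{hss}.

\begin{proof}[Proof of Corollary \ref{minimal}]
The manifold $\bar M$ is simply connected \cite{Ko}, and $M$ is connected by Frankel's theorem. So $M$ separates $\bar M$. Let $t$ be the signed distance from $M$. By the Riccati equation and $\Ric\ge2N+2$, the area element of the parallel hypersurfaces is at most $e^{-(N+1)t^2}$ up to the cut locus. Choose $t_0$ so that $\Omega=\{t>t_0\}$ has half the volume. Approximating the characteristic function of $\Omega$ by Lipschitz functions of $t$, and using Theorem \ref{main}, we obtain
\[
\tfrac12h_N|\bar M|\le|\partial\Omega|\le e^{-(N+1)t_0^2}\,|M| .
\]
If $|M|=\frac12h_N|\bar M|$, then $t_0=0$ and equality holds in \eqref{cheeger}. The remaining assertions follow from Theorems \ref{main} and \ref{hss}.
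\end{proof}

\end{document}
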